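\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\pf{\medbreak\noindent{\bf Proof:}\enspace}
\def\qed{{\bf QED}}
\def\R{{\bf R}}
\def\D{{\mathbb D}}
\def\eps{\varepsilon}
\def\Tr{{\rm Tr}\,}
\def\la{\langle}
\def\ra{\rangle}

\title{Lieb's Bound and the Second Term of the \\ Maximum Negative Ionization \\ in Very Strong Magnetic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine to second order the number of electrons which a nucleus of
charge $Z$ can bind in a homogeneous magnetic field $B\gg Z^3$. For the
three-dimensional many-electron Pauli Hamiltonian, and for fields up to
$\exp(Z^\alpha)$ with some $\alpha>0$, this number is
$$2Z-\bigl(c_*+o(1)\bigr)\frac{Z}{\sqrt{\ln (B/Z^3)}},$$
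where $c_*>0$ is an explicit integral. In particular, Lieb's bound
$N<2Z+1$ holds for large atoms in such fields. This answers a question of
Seiringer in the regime where the bound is saturated to leading order.

The second term is caused by the Pauli principle. It is governed by an
integrable system which describes the far ends of the atom, and we evaluate
it with a trace formula from scattering theory.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Definitions and background}

The subject of this paper is the Hamiltonian
\begin{equation}\label{ham}
H(N,Z,B)=\sum_{j=1}^N\Bigl(T_j-\frac{Z}{|x_j|}\Bigr)
 +\sum_{i<j}\frac1{|x_i-x_j|},\qquad T=(p+A)^2+B\sigma_3,
\end{equation}
on $\bigwedge^NL^2(\R^3;{\bf C}^2)$, where $Z\ge1$ and
${\rm curl}\,A=(0,0,B)$. The bottom of its spectrum, $E(N,Z,B)$, is
non-increasing in $N$. Let $N_{\max}$ be the largest $N$ with
$E(N,Z,B)<E(N-1,Z,B)$, and let $N_c$ be the largest $N$ for which
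$E(N,Z,B)$ is an eigenvalue. There is a ground state for $N=N_{\max}$, so
$N_{\max}\le N_c$ (see \cite{S}). Throughout,
$$L=\ln(B/Z^3).$$

For $B=0$, Lieb \cite{Lb} proved that $N_c<2Z+1$. This is far from sharp,
since large atoms are asymptotically neutral \cite{LSST}. A strong field
changes the situation. Lieb, Solovej and Yngvason \cite{LSY} showed that
$\liminf N_{\max}/Z\ge2$ when $Z$ and $L$ tend to infinity, and conjectured
that the limit is $2$. The search for a matching upper bound led Brummelhuis
and Ruskai \cite{BR1,BR2} to one-dimensional models built from the
regularized Coulomb potentials $V_m$, which were analyzed by Ruskai and
Werner \cite{RW}. An account of this program is given in \cite{BRW}.

For (\ref{ham}) itself, Seiringer \cite[Theorem 2]{S} proved
\begin{equation}\label{seir}
N_c<2Z+1+C_1Z^{1/3}+C_2Z\min\{(B/Z^3)^{2/5},\,1+L^2\},
\end{equation}
and stated as an open problem whether Lieb's bound holds, at least for
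large $Z$. Nam \cite[Theorem 2]{N} obtained
\begin{equation}\label{nam}
N_c<(1.22Z+3Z^{1/3})\bigl(1+11.8Z^{-2/3}+
\min\{0.42(B/Z^3)^{2/5},\,C(1+L^2)\}\bigr).
\end{equation}
For $B\gg Z^3$ both bounds are of order $ZL^2$. Some restriction on $Z$ and
$B$ is needed for Lieb's bound, as Brummelhuis and Duclos \cite{BD} point out.

When $B\gg Z^3$, even the exact limit of $N_c/Z$ cannot show that Lieb's
bound holds. One needs the sign of the next term. Our main result identifies
this term. Let
\begin{equation}\label{cstar}
\omega(t)=\frac14\ln\frac1t-\frac{1-t}6,\qquad
c_*=-\frac4\pi\int_0^\infty
\ln\Bigl(\int_0^1\frac{k^2}{k^2+\omega(t)}\,dt\Bigr)dk .
\end{equation}
Since $\omega$ is positive on $(0,1)$ with mean $1/6$, Jensen's inequality
gives $0<c_*\le4/\sqrt6$. (A rough quadrature, which we do not use, gives
$c_*\approx1.1$.)

\begin{thm}\label{thm:main}
There is an $\alpha>0$ such that, as $L\to\infty$ with $L\le Z^\alpha$, both
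$N_{\max}$ and $N_c$ equal
$$2Z-\bigl(c_*+o(1)\bigr)\frac Z{\sqrt L},$$
uniformly in $Z$.
\end{thm}

For $B=Z^p$ with $p>3$, for example, the second term is
$-c_*Z/\sqrt{(p-3)\ln Z}$. Theorem \ref{thm:main} and (\ref{nam}) have the
following immediate consequence.

\begin{cor}\label{cor:lieb}
There are constants $C_0$ and $Z_0$ such that $N_c<2Z$ whenever $Z\ge Z_0$
and either $0\le B\le Z^3$ or $C_0Z^3\le B\le\exp(Z^\alpha)$.
\end{cor}

The remainder of the Introduction outlines the proof and lists what is left
open. Section \ref{sect:mf} studies a mean-field problem, and Section
\ref{sect:second} computes its total charge to second order. Section
\ref{sect:many} returns to the Hamiltonian (\ref{ham}).

\subsection{Outline of the proof}

In Section \ref{sect:mf} we define a number $\lambda(L)$, which does not
depend on $Z$, as the charge of a mean-field minimizer. We then prove two
statements.

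\begin{thm}\label{thm:lambda}
$\lambda(L)=2-(c_*+o(1))L^{-1/2}$ as $L\to\infty$.
\end{thm}

\begin{thm}\label{thm:transfer}
There are constants $C$ and $L_0$ such that for all $Z\ge1$, $L\ge L_0$ and
$N\in\{N_{\max},N_c\}$,
$$|N/Z-\lambda(L)|\le CL^CZ^{-1/20}.$$
\end{thm}

Theorem \ref{thm:main} follows with $\alpha=1/(20C+20)$, because the right
side is then at most $C/L$. Theorem \ref{thm:transfer} also shows that
$N_c/Z$ has a limit as $Z\to\infty$ for each large fixed value of $B/Z^3$.

The power $L^{-1/2}$ can be understood as follows. In suitable units, the
leading order density along the field is $2(2+|z|)^{-2}$, which has total
charge $2$ \cite{LSY}. The Pauli principle forces the electrons onto
different field lines, and we show that the binding energies on these lines
are spread out according to $\omega/L$. When the outermost line ceases to
bind, the electrons on the other lines still decay exponentially on the
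length scale $\sqrt L$. This cuts off the $z^{-2}$ tail of the density and
removes a charge of order $L^{-1/2}$.

\subsection{Open questions}

Corollary \ref{cor:lieb} does not settle Seiringer's problem in the window
$Z^3<B<C_0Z^3$, nor for $B>\exp(Z^\alpha)$. We have not optimized $\alpha$
or computed $C_0$. We also do not obtain a bound $N_c\le aZ+b$ valid for all
$B$, a question raised in \cite{BD}.

\section{The Mean-Field Problem}\label{sect:mf}

\subsection{Regularized Coulomb potentials}

From now on $L$ is large, $C$ denotes absolute constants, and $o(1)$ refers
to $L\to\infty$. We write $x=(y,z)\in\R^2\times\R$ and
$$\eps=1/L,\qquad \ell=\ln L,\qquad b=Ze^L/L^2,\qquad\sigma^2=2L^2e^{-L}.$$
Measuring lengths in units of $1/(ZL)$ and energies in units of $Z^2L^2$
turns (\ref{ham}) into
\begin{equation}\label{scaled}
H_N=\sum_j\Bigl(T_j-\frac\eps{|x_j|}\Bigr)+\frac1Z\sum_{i<j}\frac\eps{|x_i-x_j|},
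\end{equation}
where $T$ now has field strength $b$. We label field lines by $w=y/\sigma$
and put $d\tau=d^2w/\pi$. The density of states of the lowest Landau band is
then $\frac b{2\pi}d^2y=Z\,d\tau$, and $m=|w|^2$ is distributed under $\tau$
according to Lebesgue measure. The Coulomb potential between two lines at
distance $r$ in the $w$-plane is
$$U_r(z)=\frac\eps{\sqrt{z^2+\sigma^2r^2}} .$$
(By property (a) of \cite{RW}, the correspondingly scaled $V_j$ lies between
$U_{\sqrt{(j+1)/Z}}$ and $U_{\sqrt{j/Z}}$. Thus $Zm$ plays the role of the
angular momentum.)

The first two parts of the next lemma are variants of the delta function
estimates in \cite{LSY,BSY}. Norms without a subscript are $L^2$ norms.

\begin{lemma}\label{lem:U}
Let $0<r,r'\le4$, let $a\in\R$, and let $u\in H^1(\R)$ be real.
\begin{itemize}
\item[\rm(a)] For $I=(a-1,a+1)$ and for $I=\R$,
$$\Bigl|\int_IU_r(z-a)u(z)^2dz-u(a)^2\Bigr|
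\le C\eps(\ell+|\ln r|)\|u\|_{H^1(I)}^2 .$$
\item[\rm(b)] $\int U_ru^2\le\frac12\|u'\|^2+C(1+|\ln r|)^2\|u\|^2$.
\item[\rm(c)] $\int(U_r-U_{r'})(z-a)u(z)^2dz=2\eps\ln(r'/r)\,u(a)^2
+O(\eps\sigma^{1/2})\|u\|_{H^1}^2$.
\end{itemize}
\end{lemma}

\pf For $\eps^2\le s\le1$ we have
\begin{equation}\label{half}
\int_0^sU_r=\eps\sinh^{-1}\frac s{\sigma r}
=\frac12+O\bigl(\eps(\ell+|\ln r|)\bigr).
\end{equation}
Moreover,
\begin{equation}\label{holder}
|u(z)^2-u(a)^2|\le C|z-a|^{1/2}\|u\|_{H^1(I)}^2\qquad(z\in I).
\end{equation}
Since $U_r\le\eps/|z|$, these give (a). They also give
$\int U_ru^2\le C(1+|\ln r|)u(0)^2+C\eps\|u\|_{H^1}^2$, and (b) follows from
$u(0)^2\le\|u\|\|u'\|$. For (c), combine (\ref{holder}) with
$\int(U_r-U_{r'})=2\eps\ln(r'/r)$ and
$\int(\eps/|z|-U_r)|z|^{1/2}dz=C\eps(\sigma r)^{1/2}$. \qed

\subsection{The minimizer}

Let $\D=\{w:|w|^2\le3\}$. We consider measurable families of non-negative
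functions $f_w\in H^1(\R)$, $w\in\D$, with
$$n_w:=\|f_w\|^2\le1,\qquad\int_\D\|f_w'\|^2d\tau<\infty .$$
They define a density $\varrho$ on $\R^3$ by
$\varrho(x)dx=f_w(z)^2d\tau\,dz$, and a density
$\rho(z)=\int_\D f_w(z)^2d\tau$ on $\R$. Let
$${\cal E}[f]=\int_\D\Bigl(\|f_w'\|^2-\int U_{|w|}f_w^2\Bigr)d\tau+D(\varrho),
\qquad D(\varrho)=\frac\eps2\iint\frac{\varrho(x)\varrho(x')}{|x-x'|}dx\,dx' .$$
This is the super-strong functional of \cite{LSY}, restricted to a cylinder
and with no constraint on the total charge.

The functional is strictly convex in $f^2$. By Lemma \ref{lem:U}(b), a
minimizing sequence has bounded kinetic energy. Since
$\int f_w^6\le\|f_w'\|^2$, the functions $f^2$ are bounded in
$L^3(\D\times\R)$, and by Mazur's lemma we may assume that they converge in
$L^3$ and almost everywhere. The attraction converges because
$U_{|w|}(z)\in L^{3/2}(\D\times\R)$. The other terms and the constraint pass
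to the limit by weak lower semicontinuity and Fatou's lemma. Hence there is a
unique minimizer, which is even in $z$ and radial in $w$.

{\em From now on $f$, $\varrho$ and $\rho$ refer to this minimizer.} We set
$${\cal E}_*={\cal E}[f],\qquad\lambda=\lambda(L)=\int\rho=\int_\D n_w\,d\tau .$$
For all $w\in\R^2\setminus\{0\}$ define
$$W=\varrho*\frac\eps{|x|}-\frac\eps{|x|},\quad W_w(z)=W(\sigma w,z),\quad
h_w=-\partial_z^2+W_w,\quad\mu_w=-\inf_{\|u\|\le1}\la u,h_wu\ra\ge0 .$$
Comparing $f$ with $((1-t)f^2+tg^2)^{1/2}$ for small $t$ shows that $f$
minimizes $\int_\D\la g_w,h_wg_w\ra d\tau$ among admissible families $g$.
Therefore, for $w\in\D$ outside a null set which we discard,
\begin{equation}\label{EL}
h_wf_w=-\mu_wf_w,\qquad n_w=1\ \hbox{ if }\mu_w>0,
\end{equation}
and consequently
\begin{equation}\label{dual}
{\cal E}_*=-\int_\D\mu_w\,d\tau-D(\varrho).
\end{equation}
Since $\la f_w,h_wf_w\ra\le0$ and $W_w\ge-U_{|w|}$, Lemma \ref{lem:U}(b) gives
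\begin{equation}\label{H1}
\|f_w\|_{H^1}\le C\Lambda_w\sqrt{n_w},\qquad\Lambda_w:=1+\bigl|\ln|w|\bigr| .
\end{equation}
All powers of $\Lambda_w$ are integrable over $\D$. Hence $\rho\le C$ and,
by Lemma \ref{lem:U}(a), $0\le W_w+U_{|w|}\le C$ for $w\in\D$. Each $f_w$ is
thus $C^1$, and is either strictly positive or identically zero.

\subsection{The leading order}

Let
$$e_0(z)=\frac1{2+|z|},\qquad\rho_0=2e_0^2,\qquad
h_0=-\partial_z^2-\delta(z)+\rho_0 .$$
Here $\rho_0$ is the hyperstrong density of \cite{LSY}. One checks that
$\|e_0\|=1$, $e_0(0)^2=\frac14$, $\int e_0^4=\frac1{12}$ and $h_0e_0=0$.
The last identity implies
\begin{equation}\label{gsr}
\la u,h_0u\ra=\int e_0^2\bigl((u/e_0)'\bigr)^2\ge0 .
\end{equation}
We shall twice use an elementary fact: if $F>0$ decreases to zero on
$(a,\infty)$ and $c>0$, then
\begin{equation}\label{KO}
F''\ge cF^2\quad\hbox{implies}\quad F(z)\le\frac6{c(z-a)^2}.
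\end{equation}
Indeed, multiplying by $-F'$ and integrating to infinity gives
$(F')^2\ge\frac{2c}3F^3$, that is, $(F^{-1/2})'\ge\sqrt{c/6}$.

\begin{prop}\label{prop:lead}
The minimizer has the following properties.
\begin{itemize}
\item[\rm(i)] $\rho(z)\le C(1+|z|)^{-2}$, and $\lambda\to2$.
\item[\rm(ii)] For $w\in\D$, the negative spectral subspace of $h_w$ has
dimension at most one, and $f_w(z')\le2f_w(z)$ for $0<z\le z'$.
\item[\rm(iii)] $\int_\D\|f_w-\sqrt{n_w}\,e_0\|_{H^1}^2\,d\tau\to0$.
\end{itemize}
\end{prop}

\pf Lemma \ref{lem:U}(a) and (\ref{H1}) allow us to replace all potentials
in ${\cal E}[f]$ by delta functions at a cost $O(\eps\ell)$. Completing the
square, we get
$${\cal E}[f]=\int_\D\la f_w,h_0f_w\ra d\tau+\tfrac12\|\rho-\rho_0\|^2
-\tfrac12\|\rho_0\|^2+O(\eps\ell).$$
The same formula holds for the trial family $e_0(z){\bf1}(|w|^2\le2)$, for
which the first two terms vanish. Hence
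\begin{equation}\label{gap}
\int_\D\la f_w,h_0f_w\ra d\tau+\|\rho-\rho_0\|^2\le C\eps\ell .
\end{equation}

(i) Since $\int_{-8}^8\rho_0=1.6$, we have $\int_{-8}^8\rho\ge1.5$. For
$w\in\D$ and $|z|\ge20$ this part of the charge produces a potential of at
least $1.5\,\eps/(|z|+9)\ge\eps/|z|$. Therefore
\begin{equation}\label{screen}
W_w(z)\ge\int_{|z'|>8}U_4(z-z')\rho(z')dz'\ge0\qquad(|z|\ge20).
\end{equation}
By (\ref{EL}), each $f_w$ is convex and hence decreasing on $[20,\infty)$,
and so $\rho$ decreases there too. For $z\ge21$ we keep only
$z'\in[z-1,z]$ in (\ref{screen}) and obtain $W_w\ge\rho/3$ from (\ref{half}).
Thus $\rho''\ge2\int f_wf_w''\,d\tau\ge\frac23\rho^2$, and (\ref{KO}) gives
the bound on $\rho$. Together with (\ref{gap}) it implies
$\lambda\to\int\rho_0=2$.

(ii) By (\ref{screen}), $W_w\ge-\eps|z|^{-1}{\bf1}(|z|\le20)\ge-1/(4z^2)$.
Hardy's inequality shows that $h_w\ge0$ on functions vanishing at the
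origin, which proves the first claim. Next let $M$ be the maximum of $f_w$ on
$[z,\infty)$. If it is not attained at $z$, it is attained at a critical
point $z_*\le20$. On $[z,z_*]$ we have $f_w''(s)\ge-\eps M/s$, so
$f_w'(s)\le\eps M\ln(20/s)$. Integrating gives $M-f_w(z)\le20\eps M\le M/2$.

(iii) The function $u_w=f_w-2f_w(0)e_0$ vanishes at the origin and
$\la u_w,h_0u_w\ra=\la f_w,h_0f_w\ra$. The definition of $h_0$, and
(\ref{gsr}) with the Schwarz inequality, give
$$\|u_w'\|^2\le\la f_w,h_0f_w\ra,\qquad u_w(z)^2\le(2+|z|)\la f_w,h_0f_w\ra .$$
By (i) we also have $\int u_w(z)^2d\tau\le C(1+|z|)^{-2}$. Hence (\ref{gap})
and dominated convergence yield $\int\|u_w\|_{H^1}^2d\tau\to0$. Finally,
$|\sqrt{n_w}-2f_w(0)|\le\|u_w\|$. \qed

\subsection{Binding energies on the field lines}

We now write $f_m$, $n_m$, $h_m$ and $\mu_m$ with $m=|w|^2>0$. Monotonicity
of the binding energy in $m$ was derived from superharmonicity in
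\cite{LSY}, and in \cite{HS} for the discrete model with potentials $V_m$.
We borrow that idea for part (iii) below. Our main need, however, is the size
of $\mu_m$.

\begin{prop}\label{prop:mu}
As $L\to\infty$ the following hold.
\begin{itemize}
\item[\rm(i)] $n_m\to{\bf1}(m<2)$ in $L^1(0,3)$, and
$\mu_m/\eps\to\omega(m/2)$ in measure on $(0,2)$.
\item[\rm(ii)] $\mu_w\le C\eps\Lambda_w^3$ for $w\in\D$.
\item[\rm(iii)] $h_w\ge0$ for $w\notin\D$.
\end{itemize}
\end{prop}

\pf Apply Lemma \ref{lem:U}(c) to both parts of $W$, and recall that the
average of $\ln|w-w''|^2$ over the circle $|w''|^2=m''$ is $\ln\max(m,m'')$.
For $m,m'\in(0,3]$ this gives
\begin{equation}\label{diff}
\la u,(h_{m'}-h_m)u\ra=\eps\int_m^{m'}\Bigl[u(0)^2-\int_0^t\|f_{m''}u\|^2dm''\Bigr]
\frac{dt}t+O(\eps\sigma^{1/2})\|u\|_{H^1}^2 .
\end{equation}
By Proposition \ref{prop:lead}(iii) and Chebyshev's inequality, there is a
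set $G\subset\{m:n_m>0\}$ with $\int_Gn_m\,dm\to2$, on which
$f_m/\sqrt{n_m}\to e_0$ uniformly in $H^1$. For $m\in G$ we use
$u=f_m/\sqrt{n_m}$ as a trial function for $h_{m'}$. Using Proposition
\ref{prop:lead}(iii) once more inside the bracket, we find
\begin{equation}\label{compare}
\frac{\mu_{m'}-\mu_m}\eps\ge\int_{m'}^m\Bigl[\frac14-\frac1{12}\int_0^tn_{m''}dm''
+o(1)\Bigr]\frac{dt}t-o(1),
\end{equation}
with errors uniform in $t$, $m\in G$ and $m'\in(0,3]$.

The bracket is at least $\frac1{12}-o(1)$. Since $n\le1$, the set $G$
contains a point $m\ge2-o(1)$. It follows that $\mu_{m'}>0$, and hence
$n_{m'}=1$, for $m'\le2-o(1)$. As $\lambda\to2$, this proves that
$n_m\to{\bf1}(m<2)$. It also shows that $(0,2)\setminus G$ has measure
$o(1)$, and that there are points $m_1,m_2=2+o(1)$ with $m_1\in G$ and
$n_{m_2}<1$. By (\ref{EL}), $\mu_{m_2}=0$.

Now
$$\int_m^2\Bigl(\frac14-\frac t{12}\Bigr)\frac{dt}t=\omega(m/2).$$
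Taking $m=m_1$ in (\ref{compare}) gives
$\mu_{m'}/\eps\ge\omega(m'/2)-o(1)$. Taking $m'=m_2$ gives
$\mu_m/\eps\le\omega(m/2)+o(1)$ for $m\in G$. Both hold uniformly on compact
subsets of $(0,2]$, which proves (i).

For (ii), use (\ref{diff}) with $m'=m_2$ and $u=f_m$, together with
$h_{m_2}\ge0$, (\ref{EL}) and (\ref{H1}).

For (iii), fix a real $u\in C_c^\infty(\R)$. The function
$(y,a)\mapsto-\int W(y,z+a)u(z)^2dz$ is subharmonic where $y\ne0$, and its
upper limit at infinity is at most zero. On the cylinder
$|y|^2=\sigma^2m_2$ it is at most $\|u'\|^2$, because $h_{m_2}\ge0$. By the
maximum principle the same bound holds outside the cylinder. \qed

\section{The Charge to Second Order}\label{sect:second}

\subsection{An integrable problem on the half-line}

Away from the nucleus $W_w$ is close to $\rho$. We therefore study potentials
which are superpositions of the squares of their own decaying solutions.

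For a bounded function $R\ge0$ on $[0,\infty)$ and $\mu>0$, let
\begin{equation}\label{kappa}
\kappa_\mu[R]=\min\Bigl\{\int_0^\infty\bigl((g')^2+(R+\mu)g^2\bigr):
g\in H^1,\ g(0)=1\Bigr\},
\end{equation}
and let $g_\mu[R]$ be the minimizer. It is the positive decaying solution of
$g''=(R+\mu)g$ with $g(0)=1$, and it satisfies
\begin{equation}\label{rate}
\kappa_\mu[R]=-g'(0),\qquad\sqrt\mu\le-g'/g\le\sqrt{\mu+\sup R}.
\end{equation}

The system in the next lemma is a continuum version of the classical Garnier
system. We solve it with two standard tools of scattering theory: the third
order equation for squared solutions (see, e.g., \cite{DT}), and the first
trace formula of the type introduced by Buslaev and Faddeev \cite{BF}.

\begin{lemma}\label{lem:exact}
Let $\nu\ne0$ be a positive measure on $[\mu_0,\infty)$, $\mu_0>0$, with
finite total mass $|\nu|$ and finite first moment. Put
${\cal T}R=\int g_\mu[R]^2d\nu(\mu)$. There is a bounded $P\ge0$ with
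${\cal T}P=P$, and it has the following properties.
\begin{itemize}
\item[\rm(i)] $P(z)\le3/z^2$, and $\|R-P\|\le\|R-{\cal T}R\|$ for every
bounded $R\ge0$ in $L^2$.
\item[\rm(ii)] $\displaystyle\int\kappa_\mu[P]^2d\nu=\frac12|\nu|^2+\int\mu\,d\nu$.
\item[\rm(iii)] $\displaystyle\int_0^\infty P=\frac2\pi\int_0^\infty
\ln\Bigl(1+\frac12\int\frac{d\nu(\mu)}{k^2+\mu}\Bigr)dk$.
\end{itemize}
\end{lemma}

\pf The functional
$$\int\bigl(\|g_\mu'\|^2+\mu\|g_\mu\|^2\bigr)d\nu
+\frac12\int_0^\infty\Bigl(\int g_\mu^2\,d\nu\Bigr)^2dz$$
is convex, lower semicontinuous and coercive on real families in
$L^2(d\nu;H^1)$ with $g_\mu(0)=1$. It is finite for
$g_\mu=e^{-\sqrt\mu z}$, so it has a minimizer. With $P=\int g_\mu^2d\nu$,
the Euler--Lagrange equation says that $g_\mu=g_\mu[P]$. By (\ref{rate}),
$g_\mu\le e^{-\sqrt\mu z}$. Thus $P$ decays exponentially, and we may
differentiate under the $\nu$-integral for $z>0$.

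(i) We have $P''\ge2P^2$, so the first claim follows from (\ref{KO}). Using
$g_\mu[P]$ as a trial function for $\kappa_\mu[R]$, and conversely, we get
$\int(R-P)(g_\mu[P]^2-g_\mu[R]^2)\ge0$. Integration over $\nu$ gives
$\int(R-P)(P-{\cal T}R)\ge0$, that is,
$\|R-P\|^2\le\int(R-P)(R-{\cal T}R)$.

(ii) The quantity $\int((g_\mu')^2-\mu g_\mu^2)d\nu-\frac12P^2$ has zero
derivative and vanishes at infinity. Let $z\to0$, and note that $P(0)=|\nu|$.

(iii) For $k>0$ let
$${\cal L}_kF=F'''-4(P-k^2)F'-2P'F .$$
The kernel of ${\cal L}_k$ is spanned by products of solutions of
$-\phi''+P\phi=k^2\phi$. Hence it is spanned by $|\phi|^2$,
${\rm Re}\,\phi^2$ and ${\rm Im}\,\phi^2$, where $\phi(z,k)$ is the Jost
solution, asymptotic to $e^{ikz}$ at infinity. Direct calculation gives
${\cal L}_k(g_\mu^2)=4(k^2+\mu)(g_\mu^2)'$ and ${\cal L}_k1=-2P'$. Because
$P=\int g_\mu^2d\nu$, the function
$$F_k=1+\frac12\int\frac{g_\mu^2}{k^2+\mu}\,d\nu$$
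satisfies ${\cal L}_kF_k=0$. It tends to $1$ at infinity, so
$F_k=|\phi(\cdot,k)|^2$.

The Jost function $\phi(0,k)$ is analytic for ${\rm Im}\,k>0$ and continuous
up to the real axis. Since $P\ge0$, it has no zeros in the closed upper
half-plane. The Volterra equation for $\phi$ and the Riemann--Lebesgue lemma
give
$$\phi(0,k)=1+\frac i{2k}\int_0^\infty P+o(1/|k|)$$
as $|k|\to\infty$ there. Integrating $\ln\phi(0,k)$ around a large half-disc
and taking real parts, we obtain
$\int_\R\ln|\phi(0,k)|\,dk=\frac\pi2\int_0^\infty P$. The left side equals
$\int_0^\infty\ln F_k(0)\,dk$. \qed

\subsection{Proof of Theorem \ref{thm:lambda}}

Put $z_0=\eps^2$ and
$$\theta=(\eps\ell)^{2/3}=o(\sqrt\eps).$$
We apply Lemma \ref{lem:exact} on the half-line $[z_0,\infty)$, taking for
$\nu$ the image of the measure $f_w(z_0)^2d\tau$ under
$w\mapsto\mu_w+\eps^2$. By Propositions \ref{prop:lead}(iii) and
\ref{prop:mu},
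\begin{equation}\label{nu}
f_m(z_0)^2\to\tfrac14{\bf1}(m<2)\ \hbox{ in }L^1(0,3),\qquad
|\nu|\to\tfrac12,\qquad\int\mu\,d\nu\le C\eps .
\end{equation}

\medskip\noindent{\em Step 1: $\rho$ is close to $P$.}
In the repulsive part of $W_w(z)$ we treat the charge in $(z-1,z+1)$ by
Lemma \ref{lem:U}(a), and the remaining charge by Proposition
\ref{prop:lead}(i). For $w\in\D$ and $z\ge z_0$ this gives
$$|W_w(z)-\rho(z)|\le\frac{C\eps}z+C\eps q_w(z),$$
where
$$q_w(z)=\int_\D\bigl(\ell+\bigl|\ln|w-w'|\bigr|\bigr)
\|f_{w'}\|_{H^1(z-1,z+1)}^2\,d\tau(w').$$
By (\ref{H1}), $\int q_w\le C\ell$ uniformly in $w$.

Let $f_w\ne0$ and $g_w=g_{\mu_w+\eps^2}[\rho]$. The Wronskian
$f_w'g_w-f_wg_w'$ vanishes at infinity and has derivative
$(W_w-\rho-\eps^2)f_wg_w$. For $z'\ge z$ we have $f_w(z')\le2f_w(z)$ and,
by (\ref{rate}), $g_w(z')\le e^{-\eps(z'-z)}g_w(z)$. Hence, for all
$z\ge z_0$,
\begin{equation}\label{ricc}
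\Bigl|\frac{f_w'}{f_w}-\frac{g_w'}{g_w}\Bigr|(z)\le
C\int_z^\infty\Bigl(\frac\eps{z'}+\eps q_w(z')+\eps^2\Bigr)
e^{-\eps(z'-z)}dz'\le C\eps\ell .
\end{equation}
Now ${\cal T}\rho=\int f_w(z_0)^2g_w^2\,d\tau$. For
$z\le S:=1/(\eps\ell)$, integration of (\ref{ricc}) gives
$|\rho-{\cal T}\rho|\le C\eps\ell\,z\rho$. For $z\ge S$ we have
$\rho\le Cz^{-2}$ and ${\cal T}\rho\le CS^{-2}e^{-2\eps(z-S)}$. Since
$\|z\rho\|\le C$, Lemma \ref{lem:exact}(i) yields
$$\|\rho-P\|\le\|\rho-{\cal T}\rho\|\le C\eps\ell .$$
We use the Schwarz inequality for $z\le1/\theta$, and the bounds
$\rho,P\le Cz^{-2}$ for larger $z$, to conclude that
\begin{equation}\label{L1}
\int_{z_0}^\infty|\rho-P|\le C\theta .
\end{equation}

\medskip\noindent{\em Step 2: the value of $|\nu|$.}
Since $f_w$ is even, $f_w'(z_0)=\int_0^{z_0}(W_w+\mu_w)f_w$. On $[0,z_0]$ we
have $|f_w-f_w(z_0)|\le C\eps\Lambda_w$ by (\ref{H1}). Thus (\ref{half}),
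the bound $|W_w+U_{|w|}|\le C$ and Proposition \ref{prop:mu}(ii) give
$$|f_w'(z_0)+\tfrac12f_w(z_0)|\le C\eps\ell\Lambda_w^4 .$$
The minimizers in (\ref{kappa}) are bounded by $1$, so (\ref{L1}) implies
$|\kappa_\mu[\rho]-\kappa_\mu[P]|\le C\theta$. Combining these two estimates
with (\ref{ricc}) at $z=z_0$, we find
$$\bigl\|\kappa_\mu[P]-\tfrac12\bigr\|_{L^2(d\nu)}\le C\theta .$$
Lemma \ref{lem:exact}(ii) and (\ref{nu}) now give
$\frac14|\nu|=\frac12|\nu|^2+O(\theta)$, and therefore
$|\nu|=\frac12+O(\theta)$.

\medskip\noindent{\em Step 3: the trace formula.}
By (\ref{L1}), $\lambda=2\int P+O(\theta)$. By Step 2,
$$\frac4\pi\int_0^\infty\ln\Bigl(1+\frac{|\nu|}{2k^2}\Bigr)dk
=4\sqrt{|\nu|/2}=2+O(\theta).$$
We subtract this from twice the formula in Lemma \ref{lem:exact}(iii) and
replace $k$ by $\sqrt\eps\,k$. The result is
$$\frac{\lambda-2}{\sqrt\eps}=\frac4\pi\int_0^\infty
\ln\frac{2\eps k^2+J(k)}{2\eps k^2+|\nu|}\,dk+o(1),\qquad
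J(k)=\int\frac{k^2\,d\nu(\mu)}{k^2+\mu/\eps}.$$
Jensen's inequality and (\ref{nu}) give $1\ge J(k)/|\nu|\ge k^2/(k^2+C)$.
The integrand therefore lies between $-\ln(1+C/k^2)$ and $0$. For fixed $k$,
(\ref{nu}) and Proposition \ref{prop:mu}(i) show that
$$\frac{J(k)}{|\nu|}\to\int_0^1\frac{k^2\,dt}{k^2+\omega(t)}.$$
By dominated convergence, $(\lambda-2)/\sqrt\eps\to-c_*$. \qed

\section{The Many-Electron Problem}\label{sect:many}

It remains to prove Theorem \ref{thm:transfer}. As in \cite{LSST,Sol}, we use
the energy to control the electrons near the nucleus, and screening to
exclude electrons far away. The energy estimates follow the pattern of
\cite{LSY}, but we need errors which are a negative power of $Z$ times a
power of $L$. We write $O^*(X)$ for a quantity bounded in absolute value by
$CL^CX$.

Let $E_M$ be the ground state energy of (\ref{scaled}) with $M$ electrons,
and let $N$ be $N_{\max}$ or $N_c$. Then $E_N=\inf_ME_M$. Let $\Psi$ be a
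normalized ground state of $H_N$. We denote expectations and probabilities in
this state by $\la\cdot\ra$ and ${\rm Pr}$.

We use two known a priori bounds. The first is $N\le CZL^2$, from
(\ref{seir}). The second is
$$E(N,Z,B)\ge-C(N+Z)Z^2L^2$$
for all $N$ and large $L$ (\cite[Lemma 1(c)]{S}; see also
\cite[Section 3.1]{N}). We apply it with charge $2Z$. Since
$H(N,Z,B)\ge\frac12\sum T_j+\frac12H(N,2Z,B)$ and $E_N\le0$, we obtain in
scaled units
\begin{equation}\label{kin}
\Bigl\la\sum_j(1+T_j)\Bigr\ra=O^*(Z).
\end{equation}
Let $\Pi$ be the projection onto the lowest Landau band, and
$\Pi^\perp=1-\Pi$. We recall that $T\ge p_z^2+2b\Pi^\perp$, that
$T\Pi=p_z^2\Pi$, and that the transverse kernel of $\Pi$ equals $b/2\pi$ on
the diagonal. Note also that $b\ge Z$.

\subsection{Upper bound on the energy}

\begin{lemma}\label{lem:upper}
$E_N\le Z{\cal E}_*+CZ^{1/2}$.
\end{lemma}

\pf Let $k_w$ be the normalized transverse coherent state in the lowest
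Landau band centered at $\sigma w$. Its density is
$Ze^{-Z|w'-w|^2}d\tau(w')$, and $Z\int_{\R^2}|k_w\ra\la k_w|\,d\tau$ is the
transverse part of $\Pi$. With $M=\lfloor\lambda Z\rfloor$, the operator
$$\gamma=\frac M\lambda\int_\D|k_w\otimes f_w\ra\la k_w\otimes f_w|\,d\tau$$
therefore satisfies $0\le\gamma\le1$ and $\Tr\gamma=M$. Lieb's variational
principle \cite{Lb2} bounds $E_M$ by the one-body energy of any such
$\gamma$ plus its direct Coulomb energy.

The density of $\gamma$ is $M/\lambda=Z+O(1)$ times a transverse Gaussian
average of $\varrho$. Averaging does not increase $D$. It changes the
attraction energy of $\varrho$ by at most
$$\int_\D d\tau(w)\,\sup_zf_w^2\int 2\eps\Bigl|\ln\frac{|w'|}{|w|}\Bigr|
Ze^{-Z|w'-w|^2}d\tau(w')\le CZ^{-1/2},$$
by (\ref{H1}) and
$\|\ln|\cdot+a|-\ln|\cdot|\,\|_{L^{3/2}(\D)}\le C|a|$. The kinetic energy of
$\gamma$ is $(M/\lambda)\int\|f_w'\|^2d\tau$. Since $E_N\le E_M$, the lemma
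follows. \qed

\subsection{Lower bound on the energy}

With $\delta_t(z)=\pi^{-1/2}te^{-t^2z^2}$, the Coulomb potential is the
Gaussian integral
$$\frac\eps{|x|}=2\eps\int_0^\infty e^{-t^2|y|^2}\delta_t(z)\frac{dt}t .$$
We set $s=Z^{1/2}$ and define the regularization
$$K(x)=2\eps\int_0^{s/\sigma}e^{-t^2|y|^2}\delta_{\min(t,s)}(z)\frac{dt}t .$$
It is positive definite, and $K(0)\le Cs$ because $2\eps\ln(1/\sigma)\le1$.
For a signed measure $\xi$ let $D_K(\xi)=\frac12\iint K(x-x')d\xi(x)d\xi(x')$.

\begin{lemma}\label{lem:lower}
The measure $\xi=Z^{-1}\sum_j\delta_{x_j}-\varrho$ satisfies
$\la D_K(\xi)\ra=O^*(Z^{-1/4})$.
\end{lemma}

\pf Let $K_1$ be defined like $K$, but with $\delta_t$ in place of
$\delta_{\min(t,s)}$, so that $K_1\le\eps/|x|$. By (\ref{holder}), for every
$x'$,
$$\pm(K-K_1)(x-x')\le Cs^{-1/2}(1+p_z^2)$$
as quadratic forms in $x$. Next, $n_{w'}\le1$ implies
$\delta_t*f_{w'}^2\le1+p_z^2$ as forms, while
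$\int e^{-t^2\sigma^2|w-w'|^2}d\tau(w')\le(t\sigma)^{-2}$. Integration over
$t>s/\sigma$ gives
$$\bigl(\eps|x|^{-1}-K_1\bigr)*\varrho\le s^{-2}(1+p_z^2).$$

The first estimate allows us to bound the repulsion in $H_N$ from below in
terms of $K$. We then use the identity
$$\frac1Z\sum_{i<j}K(x_i-x_j)=\sum_j(K*\varrho)(x_j)-ZD_K(\varrho)+ZD_K(\xi)
-\frac N{2Z}K(0).$$
The two estimates allow us to replace $K*\varrho$ by $\eps|x|^{-1}*\varrho$,
and they show that $D_K(\varrho)\le D(\varrho)+Cs^{-1/2}$. All errors are
controlled by (\ref{kin}). If $\gamma$ is the one-particle density matrix of
$\Psi$, we arrive at
\begin{equation}\label{lin}
E_N\ge\Tr(T+W)\gamma-ZD(\varrho)+Z\la D_K(\xi)\ra-O^*(Z^{3/4}).
\end{equation}

We split the trace using $\Pi$ and $\Pi^\perp$. On the range of $\Pi^\perp$,
averaging the bounds $T\ge2b$ and $T\ge(p+A)^2-b$ gives
$T\ge\frac12(p+A)^2+\frac b2\ge\eps/|x|$, by the diamagnetic inequality.
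Hence $\Pi^\perp(T+W)\Pi^\perp\ge0$.

Since $0\le\Pi\gamma\Pi\le\Pi$, the diagonal of $\Pi\gamma\Pi$ at a
transverse point $y$ is an operator $\gamma_y$ on $L^2(\R)$ with
$0\le\gamma_y\le b/2\pi$. Propositions \ref{prop:lead}(ii) and
\ref{prop:mu}(iii) therefore give
$$\Tr(T+W)\Pi\gamma\Pi=\int\Tr(h_{y/\sigma}\gamma_y)\,d^2y
\ge-Z\int_\D\mu_w\,d\tau .$$

For the cross terms, let $\psi=\Pi\psi$ and
$a(y)=\|\psi(y,\cdot)\|_{H^1(\R)}^2$. Then $a(y)\le\frac b{2\pi}\int a$.
Integrating first over $z$, and then splitting the $y$-integral at
$|y-y'|=b^{-1/2}$, we find
$$\int\frac{|\psi(x)|^2}{|x-x'|^2}dx\le\pi\int\frac{a(y)}{|y-y'|}d^2y
\le2\pi\sqrt b\int a .$$
By Minkowski's inequality, $\Pi W^2\Pi\le C\sqrt b\,(1+T)$. Together with
$\Pi^\perp\le T/2b$, the Schwarz inequality and (\ref{kin}), this gives
$$|\Tr\Pi^\perp W\Pi\gamma|\le Cb^{-1/4}\Tr(1+T)\gamma=O^*(Z^{3/4}).$$

Inserting these three bounds in (\ref{lin}) and using (\ref{dual}), we get
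$$E_N\ge Z{\cal E}_*+Z\la D_K(\xi)\ra-O^*(Z^{3/4}).$$
Comparison with Lemma \ref{lem:upper} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:transfer}}

For $R\ge1$ let
$$\chi_R(x)=\int_0^1e^{-t^2|x|^2/R^2}dt,\qquad X_R=\frac1Z\sum_j\chi_R(x_j).$$
Then $1-|x|^2/R^2\le\chi_R\le\min(1,R/|x|)$, and Proposition
\ref{prop:lead}(i) gives
\begin{equation}\label{mean}
0\le\lambda-\int\chi_R\varrho\le C/R .
\end{equation}
Both $\chi_R$ and $K-\frac{2\eps}{\sqrt\pi R}\chi_R$ are positive definite,
and $\chi_R(0)=1$. The Schwarz inequality for the kernel $\chi_R(x-x')$,
applied to $\xi$ and a unit charge at the origin, gives
$(\int\chi_R\,d\xi)^2\le CRL\,D_K(\xi)$. Hence, by Lemma \ref{lem:lower},
\begin{equation}\label{var}
\Bigl\la\Bigl(X_R-\int\chi_R\varrho\Bigr)^2\Bigr\ra=O^*(RZ^{-1/4}).
\end{equation}

We first show that the nucleus is over-screened with high probability. Since
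$\lambda\to2$, (\ref{mean}) provides an absolute constant $R_0$ with
$\int\chi_{R_0}\varrho\ge1.8$. By (\ref{var}), the event
${\cal G}=\{X_{R_0}\ge1.7\}$ has
${\rm Pr}({\cal G}^c)=O^*(Z^{-1/4})$. Because $N\le CZL^2$ and
$\chi_{R_0}\le R_0/|x|$, there is a radius $R_1=CL^2$ such that, on
${\cal G}$, at least $1.6Z$ electrons lie in the ball $|x|\le R_1$. Put
$R_2=10R_1Z^{1/20}$. Then
\begin{equation}\label{over}
\frac1Z\sum_{i\ge2}\frac1{|x_1-x_i|}\ge\frac{1.4}{|x_1|}
\qquad\hbox{on }{\cal G}\cap\{|x_1|\ge R_2\}.
\end{equation}

Next we use Lieb's multiplier argument \cite{Lb}, in the form given in
\cite{BR1,S}. For a real bounded Lipschitz function $\varphi$ of $x_1$,
$$\la\varphi\Psi,(H_N-E_N)\varphi\Psi\ra=\la|\nabla\varphi|^2\ra .$$
Since $T_1\ge0$ and $H_{N-1}\ge E_{N-1}\ge E_N$, it follows that
$$\Bigl\la\varphi(x_1)^2\Bigl(\frac1Z\sum_{i\ge2}\frac1{|x_1-x_i|}
-\frac1{|x_1|}\Bigr)\Bigr\ra\le L\la|\nabla\varphi|^2\ra .$$
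By truncation and monotone convergence this extends to
$\varphi(x)=(|x|-R_2)_+/\sqrt{|x|}$, for which $|\nabla\varphi|^2\le1/R_2$.
With (\ref{over}) we obtain
$$0.4\,\bigl\la(1-R_2/|x_1|)_+^2\bigr\ra\le1.4\,{\rm Pr}({\cal G}^c)+L/R_2,$$
and hence ${\rm Pr}(|x_1|\ge2R_2)=O^*(Z^{-1/20})$.

Finally, let $R=R_2Z^{1/40}$. Then
$$0\le\frac NZ-\la X_R\ra=\frac NZ\la1-\chi_R(x_1)\ra
\le\frac NZ\Bigl(\frac{4R_2^2}{R^2}+{\rm Pr}(|x_1|\ge2R_2)\Bigr)
=O^*(Z^{-1/20}).$$
On the other hand, (\ref{mean}) and (\ref{var}) give
$$|\la X_R\ra-\lambda|\le C/R+O^*(R^{1/2}Z^{-1/8})=O^*(Z^{-1/20}).$$
Thus $N/Z=\lambda+O^*(Z^{-1/20})$. This proves Theorem \ref{thm:transfer},
and with it Theorem \ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{BSY} B. Baumgartner, J.P. Solovej and J. Yngvason, ``Atoms in strong
magnetic fields: the high field limit at fixed nuclear charge'', {\em Commun.
Math. Phys.} {\bf 212}, 703--724 (2000).

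\bibitem{BD} R. Brummelhuis and P. Duclos, ``Effective Hamiltonians for atoms
in very strong magnetic fields'', arXiv:math-ph/0502050.

\bibitem{BR1} R. Brummelhuis and M.B. Ruskai, ``A one-dimensional model for
many-electron atoms in extremely strong magnetic fields: maximum negative
ionization'', arXiv:math-ph/9902025.

\bibitem{BR2} R. Brummelhuis and M.B. Ruskai, ``One-dimensional models for
atoms in strong magnetic fields, II: anti-symmetry in the Landau levels'',
arXiv:math-ph/0308040.

\bibitem{BRW} R. Brummelhuis, M.B. Ruskai and E. Werner, ``One dimensional
regularizations of the Coulomb potential with application to atoms in strong
magnetic fields'', arXiv:math-ph/9912020.

\bibitem{BF} V.S. Buslaev and L.D. Faddeev, ``Formulas for traces for a
singular Sturm--Liouville differential operator'', {\em Soviet Math. Dokl.}
{\bf 1}, 451--454 (1960).

\bibitem{DT} P. Deift and E. Trubowitz, ``Inverse scattering on the line'',
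{\em Comm. Pure Appl. Math.} {\bf 32}, 121--251 (1979).

\bibitem{HS} C. Hainzl and R. Seiringer, ``A discrete density matrix theory
for atoms in strong magnetic fields'', arXiv:math-ph/0010005.

\bibitem{Lb2} E.H. Lieb, ``Variational principle for many-fermion systems'',
{\em Phys. Rev. Lett.} {\bf 46}, 457--459 (1981); erratum {\bf 47}, 69 (1981).

\bibitem{Lb} E.H. Lieb, ``Bound on the maximum negative ionization of atoms
and molecules'', {\em Phys. Rev. A} {\bf 29}, 3018--3028 (1984).

\bibitem{LSST} E.H. Lieb, I.M. Sigal, B. Simon and W. Thirring, ``Approximate
neutrality of large-$Z$ ions'', {\em Commun. Math. Phys.} {\bf 116}, 635--644
(1988).

\bibitem{LSY} E.H. Lieb, J.P. Solovej and J. Yngvason, ``Asymptotics of heavy
atoms in high magnetic fields: I. Lowest Landau band regions'', {\em Comm.
Pure Appl. Math.} {\bf 47}, 513--591 (1994).

\bibitem{N} P.T. Nam, ``New bounds on the maximum ionization of atoms'',
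{\em Commun. Math. Phys.} {\bf 312}, 427--445 (2012); arXiv:1009.2367.

\bibitem{RW} M.B. Ruskai and E. Werner, ``Study of a class of regularizations
of $1/|x|$ using Gaussian integrals'', arXiv:math/9902121.

\bibitem{S} R. Seiringer, ``On the maximal ionization of atoms in strong
magnetic fields'', {\em J. Phys. A} {\bf 34}, 1943--1948 (2001);
arXiv:math-ph/0006002.

\bibitem{Sol} J.P. Solovej, ``Asymptotics for bosonic atoms'', {\em Lett.
Math. Phys.} {\bf 20}, 165--172 (1990).

\end{thebibliography}

\end{document}
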